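\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,esint,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{teo}{Theorem}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{assumptions}{Assumptions}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\DD}{\mathscr{D}^{1,p}_0}
\DeclareMathOperator{\dv}{div}

\title[Sharp gradient integrability up to a rough boundary]{Sharp gradient integrability up to a rough boundary\\ for equations of $p$-Laplace type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal global integrability of the gradient for the Dirichlet problem $-\Delta_p u=f$ in an arbitrary simply connected planar open set. For every $1<p<\infty$, the Calder\'on--Zygmund estimate holds with all exponents $p<q<2p$, and its constant does not depend on the set. At $q=2p$ the gradient belongs to the weak Lebesgue space if $f\in L^\gamma$ with $\gamma>2$. This is a nonlinear counterpart of the recently proved Brennan conjecture. In every dimension, we show that Hardy's inequality alone produces a gain of integrability. When the complement is uniformly $p$-thick with constant $c_0$, the gain is at least of order $c_0^{1/(p-1)}$, and this order is optimal for $p\le N$.
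\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{10cm}
\small
\setcounter{tocdepth}{1}
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{Motivation: the value of a universal exponent}

Braglia and Brasco \cite{BB} proved that Dirichlet eigenfunctions of the Laplacian on a simply connected planar set with finite inradius belong to $W^{1,2(1+\delta)}_0$, for a universal $\delta>0$. Their exponent comes from Gehring's Lemma and is not explicit. They observed that the slit disk forces $\delta\le 1$. We show that no simply connected set is worse than the slit disk, and that the same is true for every $p$-Laplacian.

\begin{teo}
Let $1<p<\infty$, let $\Omega\subsetneq\R^2$ be a simply connected open set and let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_p u=\lambda\,|u|^{p-2}u$ with $\lambda>0$. For every $0<\delta<1$ we have $u\in W^{1,p(1+\delta)}_0(\Omega)$ and
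\[
\|\nabla u\|_{L^{p(1+\delta)}(\Omega)}\le C_{p,\delta}\,\big(\lambda^{1/p}\big)^{1+\frac{2\delta}{p(1+\delta)}}\,\|u\|_{L^p(\Omega)}.
\]
At the endpoint $\delta=1$ we have
\[
\|\nabla u\|_{L^{2p,\infty}(\Omega)}+[u]_{C^{0,1-\frac1p}(\overline\Omega)}\le C_p\,\big(\lambda^{1/p}\big)^{1+\frac1p}\,\|u\|_{L^p(\Omega)}.
\]
For every $p$, the space $L^{2p,\infty}$ cannot be replaced by $L^{2p}$, and the H\"older exponent cannot be increased.
\end{teo}

\begin{Remark}[Brennan's conjecture]
Brennan \cite{Br} conjectured that a conformal map $\varphi$ from $\Omega$ onto the unit disk satisfies $\varphi'\in L^q(\Omega)$ for $4/3<q<4$. This was proved in 2026 by OpenAI \cite{OAI}. Binder, Ivrii, Prause and Smirnov \cite{BIPS} then gave a much shorter proof of a stronger statement. The hard part of the conjecture says that the gradient of the Green function is in $L^q$ near the boundary for $q<4$. It is therefore contained in the case $p=2$ of our Main Theorem. We claim no novelty for conformal maps, where several reformulations of the conjecture were already known \cite{Be}. Both \cite{OAI} and \cite{BIPS} work with univalent functions on a disk or a half-plane. We are not aware of an earlier result of this kind for $p\ne2$.
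\end{Remark}

\subsection{Statement of the main result}

Let $N\ge2$, $1<p<\infty$, and let $\Omega\subsetneq\R^N$ be a non-empty open set. We consider the equation
\begin{equation}\label{problem}
-\dv\mathcal A(x,\nabla u)=f,\qquad\text{in }\Omega.
\end{equation}
We write $d(x)=\mathrm{dist}(x,\R^N\setminus\Omega)$ and denote the Hardy constant by
\[
\hh_p(\Omega)=\inf_{\varphi\in C^\infty_0(\Omega)}\left\{\int_\Omega|\nabla\varphi|^p\,dx\,:\,\|\varphi/d\|_{L^p(\Omega)}=1\right\}.
\]
The space $\DD(\Omega)$ is the completion of $C^\infty_0(\Omega)$ for the norm $\|\nabla\varphi\|_{L^p(\Omega)}$. If $\hh_p(\Omega)>0$, it is a space of functions containing $W^{1,p}_0(\Omega)$. As in \cite{BB}, we write $\Omega\in\mathrm{UT}_p(c_0)$ if the complement is \emph{uniformly $p$-thick}, that is
\[
\mathrm{cap}_p\big(\overline{Q_r(y)}\setminus\Omega;Q_{2r}(y)\big)\ge c_0\,\mathrm{cap}_p\big(\overline{Q_r(y)};Q_{2r}(y)\big),\qquad\text{for all }y\notin\Omega,\ r>0.
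\]
Here $Q_r(y)=y+(-r,r)^N$ and $\mathrm{cap}_p$ is the variational capacity. The size of a distribution $f$ on $\Omega$ will be measured by
\[
[f]_s=\inf\Big\{\big\||F|+d\,|g|\big\|_{L^s(\Omega)}\,:\,f=g-\dv F\Big\}\in[0,+\infty].
\]
We use two sets of hypotheses. By Lemma \ref{lm:circles}, the second is a special case of the first.

\begin{assumptions}[General case]\label{ass:1}\leavevmode
\begin{itemize}
\item[($H_\Omega$)] $\hh_p(\Omega)>0$;
\item[($H_{\mathcal A}$)] $\mathcal A$ is a Carath\'eodory map with $\langle\mathcal A(x,z),z\rangle\ge\Lambda_1|z|^p$ and $|\mathcal A(x,z)|\le\Lambda_2|z|^{p-1}$, where $0<\Lambda_1\le\Lambda_2$.
\end{itemize}
\end{assumptions}

\begin{assumptions}[Planar case]\label{ass:2}\leavevmode
\begin{itemize}
\item[($P_\Omega$)] $N=2$ and $\Omega$ is simply connected;
\item[($P_{\mathcal A}$)] $\mathcal A(x,z)=\nabla G(z)$, where $G(\tau z)=|\tau|^p\,G(z)$ for all $\tau\in\R$, and on $\R^2\setminus\{0\}$ the function $G$ is smooth with positive definite Hessian.
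\end{itemize}
\end{assumptions}

\begin{main}
There is $\kappa=\kappa(N,p,\Lambda_1,\Lambda_2)>0$ with the following property. Suppose that
\begin{itemize}
\item[(I)] either Assumptions \ref{ass:1} hold and $0<\delta\le\kappa\,\hh_p(\Omega)^{1/p}$;
\item[(II)] or Assumptions \ref{ass:2} hold and $0<\delta<1$.
\end{itemize}
Set $q=p\,(1+\delta)$ and $s=p'\,(1+\delta)$. Let $u\in\DD(\Omega)$ be a weak solution of \eqref{problem}.
\begin{itemize}
\item[(a)] If $[f]_s<+\infty$, then
\begin{equation}\label{CZ}
\|\nabla u\|_{L^q(\Omega)}+\|u/d\|_{L^q(\Omega)}\le C\,[f]_s^{\frac1{p-1}}.
\end{equation}
If in addition $u\in W^{1,p}_0(\Omega)$, then $u\in W^{1,q}_0(\Omega)$.
\item[(b)] If $f\in L^\gamma(\Omega)$ with $1<\gamma\le\infty$ and $1/\gamma\le 1/s+1/N$, then $[f]_s<+\infty$ and
\begin{equation}\label{mult}
\|\nabla u\|_{L^q(\Omega)}\le C\,\|\nabla u\|_{L^p(\Omega)}^{1-\theta}\,\|f\|_{L^\gamma(\Omega)}^{\frac{\theta}{p-1}},\qquad
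\theta=\frac{\delta}{1+\delta}\,\Big(1+\frac{p'}N-\frac{p'}\gamma\Big)^{-1}.
\end{equation}
\item[(c)] Under Assumptions \ref{ass:2}, let $f\in L^\gamma(\Omega)$ with $2<\gamma\le\infty$. Then $u$ is continuous on $\overline\Omega$, it vanishes on $\partial\Omega$, and
\begin{equation}\label{endpoint}
\|\nabla u\|_{L^{2p,\infty}(\Omega)}+[u]_{C^{0,1-\frac1p}(\overline\Omega)}\le C\,\|\nabla u\|_{L^p(\Omega)}^{1-\theta}\,\|f\|_{L^\gamma(\Omega)}^{\frac{\theta}{p-1}},
\end{equation}
where $\theta$ is given by \eqref{mult} with $\delta=1$.
\end{itemize}
Apart from the exponents involved, $C$ depends only on $N,\Lambda_1,\Lambda_2$ and a lower bound for $\hh_p(\Omega)$ in case {\rm(I)}, and only on $G$ in case {\rm(II)} and in {\rm(c)}.
\end{main}

\subsection{Comments on the assumptions and on earlier work}

Global higher integrability in bounded sets with thick complement is due to Kilpel\"ainen and Koskela \cite{KK}. Estimates of Calder\'on--Zygmund type near the natural exponent in such sets are in \cite{AP,Ph}. The result closest to ours is the Main Theorem of \cite{BB}, which allows unbounded sets. It assumes that $\mathcal A=\nabla G$, with $G$ a strictly convex $C^1$ function comparable to $|z|^p$; that $\Omega$ supports the $L^p$ Poincar\'e inequality; that $\Omega\in\mathrm{UT}_{p_0}(c_0)$ for some $p_0<p$; and that $f\in L^{\gamma_0}\cap L^\gamma$, with $\gamma_0<\gamma$ and $1/p'\le1/\gamma_0\le 1/p'+1/N$. It gives $u\in W^{1,p(1+\delta)}_0(\Omega)$ for some unspecified $\delta\le(\gamma-\gamma_0)/\gamma_0$.

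\begin{itemize}
\item \emph{The open set.} In case (I) we need neither the Poincar\'e inequality nor thickness. We have (Proposition \ref{prop:hardy})
\begin{equation}\label{hardythick}
\Omega\in\mathrm{UT}_p(c_0)\qquad\Longrightarrow\qquad\hh_p(\Omega)^{1/p}\ge c(N,p)\,c_0^{\frac1{p-1}}.
\end{equation}
For $p<N$ Hardy's inequality is strictly weaker than thickness, as the punctured ball shows. Among the sets supporting the Poincar\'e inequality, it is also necessary for \eqref{CZ} (Proposition \ref{prop:necessary}).

\item \emph{The size of $\delta$.} By \eqref{hardythick}, every $\delta\le c\,c_0^{1/(p-1)}$ is admissible in $\mathrm{UT}_p(c_0)$, with $c=c(N,p,\Lambda_1,\Lambda_2)$. No auxiliary exponent $p_0$ appears, and Lewis's self-improvement theorem \cite{Le} is not used. The power $1/(p-1)$ is optimal for all $1<p\le N$ (Proposition \ref{prop:cantor}). For $p>N$ there is nothing to optimize, since every complement is thick with $c_0=c_0(N,p)$. The range $\delta<1$ in case (II) is optimal for every $p$ (Proposition \ref{prop:slit}).

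\item \emph{The right-hand side.} Choosing $F=\mathcal A(x,\nabla u)$ and $g=0$ gives $[f]_s\le\Lambda_2\|\nabla u\|_{L^q}^{p-1}$, so the condition on $f$ in (a) is necessary. In (b) a single exponent $\gamma$ is involved, and it can be arbitrarily large. This removes the restriction $\gamma_0\le p'$, a point left open in \cite[Section 1.3]{BB}.

\item \emph{The operator.} In case (I), $\mathcal A$ need not be monotone or variational. In case (II), the homogeneity of $G$ cannot be dropped: for a suitable uniformly convex $G$ with quadratic growth, the conclusion fails for some $\delta<1$ (Proposition \ref{prop:spiral}).

\item \emph{What we do not prove.} Scaling would allow \eqref{endpoint} for $(2p)'<\gamma\le2$ too. In that range we obtain every $\delta<1$, but not the endpoint. For $N\ge3$ we determine only the order of magnitude of the best $\delta$.
\end{itemize}

\begin{Remark}
Case (I) contains the Main Theorem of \cite{BB}, including its estimate. Indeed, its hypotheses imply Assumptions \ref{ass:1}, by \cite[Lemmas 2.2 and 2.6]{BB} and \eqref{hardythick}. For $\delta\le(\gamma-\gamma_0)/\gamma_0$, define $\gamma_1$ by $1/\gamma_1=1/\gamma_0-1/p'+1/s$. Then $\gamma_0<\gamma_1\le\gamma$ and $1/\gamma_1\le1/s+1/N$. The estimate of \cite{BB} is \eqref{mult} for $\gamma_1$, followed by interpolation of $L^{\gamma_1}$ between $L^{\gamma_0}$ and $L^\gamma$.
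\end{Remark}

\subsection{Comments on the proof}

In case (I) we use no reverse H\"older inequality at the boundary. We test the equation with $u\,W^{p\delta}$, where $W$ is a slowly varying majorant of the local averages of $|u|/d$, and we absorb the error by Hardy's inequality. When $W$ is a power of $d$ this device is classical, see \cite{Da,Wa}. Related consequences of Hardy's inequality are in \cite{KZ,Se}. Since we estimate $u/d$, the boundary condition is preserved automatically.

Case (II) rests on a monotonicity formula for the distribution of the gradient of a supersolution $w$. For the $p$-Laplacian, we count the critical points of $w(x)/|x-\xi|$ above a level $\lambda$ and integrate in $\xi$. This gives
\[
\int_{\{|\nabla w|>\lambda\}}\det DT\,dx\le0,\qquad\text{where }T(x)=x-\frac{w\,\nabla w}{|\nabla w|^2}.
\]
The idea of deriving a signed area inequality from an index count for such potentials is due to \cite{OAI}, and we follow the streamlined count of \cite{BIPS}. Three further ingredients make it work in the nonlinear setting. First, we argue in the physical domain, where comparison with cones replaces superharmonicity of the logarithm of the potential. Second, $\det DT$ is a divergence plus explicit first order terms, for every $p$ and in the presence of a right-hand side. Third, the resulting inequality at a single level is a bound on the derivative in $\lambda$ of a positive quantity, and this yields the endpoint. Supersolutions then serve as barriers, and general data are reached by a comparison argument in the style of \cite{AM,CP}.

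\subsection{Plan of the paper}
Section \ref{sec:2} collects standard tools. The monotonicity formula and the resulting local estimate are in Section \ref{sec:3}, and the Main Theorem is proved in Section \ref{sec:4}. Section \ref{sec:5} discusses sharpness. In Section \ref{sec:6} we treat the Lane--Emden equation and deduce the Theorem above. Appendix \ref{app:A} proves \eqref{hardythick}, and Appendix \ref{app:B} estimates $[f]_s$.

\section{Preliminaries}\label{sec:2}

\subsection{Notation}
We write $B_r(x)$ for open balls, omit the center when it is the origin or is irrelevant, and denote by $\tau B$ the concentric dilation of $B$. Functions are extended by zero outside their domain. For $1<q<\infty$ we set
\[
\|h\|_{L^{q,\infty}}=\sup_{\lambda>0}\lambda\,|\{|h|>\lambda\}|^{1/q}.
\]
This quantity is equivalent to the weakly lower semicontinuous norm $\sup_E|E|^{1/q-1}\int_E|h|\,dx$, and
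\begin{equation}\label{kolmogorov}
\int_E|h|^m\,dx\le C_{m,q}\,|E|^{1-\frac mq}\,\|h\|^m_{L^{q,\infty}},\qquad\text{for }1\le m<q.
\end{equation}
The uncentered maximal operator $\mathcal M$ is bounded on $L^q$ and on $L^{q,\infty}$.

We fix a Whitney family of balls $\mathcal B_j=B_{r_j}(x_j)$, with $r_j=d(x_j)/8$, such that the balls $2\mathcal B_j$ have overlap bounded in terms of $N$. It comes with a partition of unity $\eta_j\in C^\infty_0(\mathcal B_j)$ on $\Omega$ satisfying $|\nabla\eta_j|\le C/r_j$.

\subsection{Basics}
Let $X^q(\Omega)$ be the space of $u\in W^{1,1}_{\rm loc}(\Omega)$ for which the norm $\|\nabla u\|_{L^q(\Omega)}+\|u/d\|_{L^q(\Omega)}$ is finite.

\begin{Lemma}\label{lm:density}
For $1<q<\infty$, the space $C^\infty_0(\Omega)$ is dense in $X^q(\Omega)$. In particular, $\DD(\Omega)=X^p(\Omega)$ if $\hh_p(\Omega)>0$. If $q>p$, then $X^q(\Omega)\cap W^{1,p}_0(\Omega)\subseteq W^{1,q}_0(\Omega)$.
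\end{Lemma}
\begin{proof}
Take $y\in\partial\Omega$ and $\chi(\tau)=\min\{(\tau-1)_+,1\}$. The functions
\begin{equation}\label{cutoff}
\zeta_n(x)=\chi(n\,d(x))\,\chi(n/|x-y|)
\end{equation}
have compact support in $\Omega$, satisfy $|\nabla\zeta_n|\le4/d$, and equal $1$ on any given compact subset for $n$ large. By dominated convergence $\zeta_nu\to u$ in $X^q(\Omega)$, and we can then mollify. For the last claim, the same approximation works once we know that $u\in L^q$. This follows by summing the $q$-th powers of $\|u\|_{L^q(Q)}\le C\,(\|\nabla u\|_{L^q(Q)}+\|u\|_{L^p(Q)})$ over a tiling by unit cubes.
\end{proof}

We will use two classical interior estimates. The first follows from the Caccioppoli and Sobolev--Poincar\'e inequalities and Gehring's Lemma, see \cite[Chapter 6]{Gi} and \cite{Iw}. The second is the local Lipschitz bound \cite{DM,Li2}, combined with the Caccioppoli inequality.

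\begin{Lemma}\label{lm:interior}
Let $u\in W^{1,p}(B_{2r})$ solve $-\dv\mathcal A(x,\nabla u)=f$ in $B_{2r}$.
\begin{enumerate}
\item Under {\rm($H_{\mathcal A}$)} there is $\delta_*=\delta_*(N,p,\Lambda_1,\Lambda_2)>0$ such that, if $f=g-\dv F$ and $p\le q\le p\,(1+\delta_*)$, then
\[
\fint_{B_r}\Big(|\nabla u|^q+\Big|\frac ur\Big|^q\Big)dx\le C\Big(\fint_{B_{2r}}\Big|\frac ur\Big|^pdx\Big)^{\frac qp}+C\fint_{B_{2r}}(|F|+r\,|g|)^{\frac q{p-1}}dx.
\]
\item If $N=2$, {\rm($P_{\mathcal A}$)} holds and $f\in L^\gamma(B_{2r})$ with $\gamma>2$, then for every $m\in\R$
\[
\|\nabla u\|_{L^\infty(B_r)}\le C\Big(\fint_{B_{2r}}\Big|\frac{u-m}r\Big|^pdx\Big)^{\frac1p}+C\Big(r^{1-\frac2\gamma}\|f\|_{L^\gamma(B_{2r})}\Big)^{\frac1{p-1}}.
\]
\end{enumerate}
\end{Lemma}

\subsection{Simply connected sets}
If $\Omega\subsetneq\R^2$ is simply connected, its complement in the Riemann sphere is a continuum containing $\infty$. The next lemma combines Hayman's argument \cite{Hay} with the pointwise Hardy inequality of \cite{Haj}.

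\begin{Lemma}\label{lm:circles}
Let $D\subseteq\R^2$ be open, and suppose that $\partial B_\varrho(y)\not\subseteq D$ for every $0<\varrho<r$. If $u$ is a limit in $W^{1,p}_{\rm loc}(\R^2)$ of functions in $C^\infty_0(D)$, then
\begin{equation}\label{circles}
\|u\|_{L^m(B_r(y))}\le2\pi r\,\|\nabla u\|_{L^m(B_r(y))},\qquad\text{for }1\le m\le p.
\end{equation}
If $\Omega\subsetneq\R^2$ is simply connected, then every $u\in X^p(\Omega)$ satisfies
\begin{equation}\label{pointwise}
|u|\le C\,d\,\mathcal M|\nabla u|\qquad\text{a.e. in }\Omega,
\end{equation}
with an absolute constant. In particular, $\hh_p(\Omega)\ge c(p)>0$.
\end{Lemma}
\begin{proof}
A function in $C^\infty_0(D)$ vanishes somewhere on each of the circles, so on that circle it is bounded by the integral of its gradient. H\"older's inequality and integration in $\varrho$ give \eqref{circles}.

For simply connected $\Omega$, this applies to every $y\notin\Omega$ and $r>0$. Given a Lebesgue point $x\in\Omega$ of $u$, let $y$ be a nearest boundary point and $B=B_{2d(x)}(y)$. Then $|u(x)-\fint_Bu|\le C\,d(x)\,\mathcal M|\nabla u|(x)$ by the usual potential estimate. The same bound holds for $|\fint_Bu|$, by \eqref{circles} with $m=1$.
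\end{proof}

\subsection{Homogeneous integrands}
Assume ($P_{\mathcal A}$). Then
\begin{equation}\label{monotone}
\langle\nabla G(z)-\nabla G(z'),z-z'\rangle\ge c\,(|z|+|z'|)^{p-2}|z-z'|^2,
\end{equation}
so the weak comparison principle holds. We write $G=H^p/p$. The function $H$ is a norm whose unit circle is smooth and positively curved, and the same holds for the dual norm $H_\circ$. We recall the identities
\[
H_\circ(\nabla H(z))=1,\qquad\nabla H_\circ(\nabla H(z))=\frac z{H(z)},
\]
and those obtained by exchanging $H$ and $H_\circ$. They show that
\[
\iota=\nabla\log H\qquad\text{and}\qquad\iota_\circ=\nabla\log H_\circ
\]
are mutually inverse diffeomorphisms of $\R^2\setminus\{0\}$. Moreover,
\begin{equation}\label{iota}
H_\circ(\iota(z))=\frac1{H(z)}\qquad\text{and}\qquad\det D\iota_\circ<0.
\end{equation}
Indeed, the quadratic form $D^2\log H_\circ(y)$ equals $-1$ on $y$ and is positive on the tangent to the level curve of $H_\circ$. For the $p$-Laplacian, $\iota(z)=\iota_\circ(z)=z/|z|^2$.

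\section{An auxiliary problem}\label{sec:3}

Throughout this section $N=2$ and ($P_{\mathcal A}$) is in force.

\subsection{A monotonicity formula}
For $\tau\ge1$ we define
\[
\rho(\tau)=\int_1^\tau\sigma^{1-p}\,d\sigma,\qquad\Theta(\tau)=\int_1^\tau\sigma^{p-1}\rho(\sigma)\,d\sigma,\qquad\Psi(\tau)=2p\,\Theta(\tau)-\tau\,\Theta'(\tau).
\]
We set all three functions equal to $0$ on $[0,1]$. Then $\Theta$ is $C^1$ and nondecreasing, with $\Theta(2)>0$ and $\Theta(\tau)\le\tau^{p+1}$. For $\tau\ge1$ we have
\begin{equation}\label{algebra}
(p-2)\,\rho(\tau)=1-\tau^{2-p},\qquad\Psi(\tau)=1-\tau^p+(p-1)\,\tau^p\rho(\tau).
\end{equation}
In the second identity, both sides vanish at $\tau=1$ and, by the first identity, both have derivative $p\,\tau^{p-1}\rho(\tau)-\tau$.

\begin{Proposition}[Monotonicity formula]\label{prop:mono}
Let $D\subseteq\R^2$ be a bounded open set with smooth boundary, such that every component of $\R^2\setminus D$ has diameter at least $\ell\in(0,+\infty]$. Let $g\in C^\infty(\overline D)$ be positive and let $w$ solve
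\begin{equation}\label{aux}
-\dv\nabla G(\nabla w)=g\quad\text{in }D,\qquad w\in W^{1,p}_0(D).
\end{equation}
Set $t=H(\nabla w)$, $c_H=\min_{|y|=1}H_\circ(y)$ and
\[
M(\lambda)=\lambda^{2p}\int_D\Theta\Big(\frac t\lambda\Big)\,dx.
\]
Then
\begin{equation}\label{mono}
M'(\lambda)\le\lambda^{p-1}\int_Dw\,g\,\rho\Big(\frac t\lambda\Big)\,dx,\qquad\text{for every }\lambda>\frac{2\,\|w\|_{L^\infty(D)}}{c_H\,\ell}.
\end{equation}
\end{Proposition}

\begin{proof}
We have $w>0$ in $D$, and $w\in C^{1,\alpha}(\overline D)$ by \cite{Li1}. By Schauder theory, $w$ is smooth on $\{x\in\overline D:t(x)>0\}$.

We have $M'(\lambda)=\lambda^{2p-1}\int_D\Psi(t/\lambda)\,dx$. Both sides of \eqref{mono} are continuous in $\lambda$, so we may assume that $\{t=\lambda\}$ has measure zero. Replacing $(w,g)$ by $(w/\lambda,g/\lambda^{p-1})$, we may also assume that $\lambda=1$. Thus $2\|w\|_{L^\infty}<c_H\ell$, and we must prove that
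\begin{equation}\label{goal}
\int_U\big[\Psi(t)-w\,g\,\rho(t)\big]\,dx\le0,\qquad\text{where }U=\{x\in D:t(x)>1\}.
\end{equation}
On $\{x\in\overline D:t(x)>0\}$ we define the smooth maps
\[
n=\nabla H(\nabla w),\qquad T(x)=x-\frac wt\,n.
\]
In Steps 1--3 we fix a point $\xi\notin\partial D\cup T(\{t=1\})$ which is a regular value of $T|_U$. By Sard's Theorem, almost every $\xi\in\R^2$ has these properties.

\smallskip\noindent
\emph{Step 1: critical points.} Let $V(x)=w(x)/H_\circ(x-\xi)$ on $D\setminus\{\xi\}$. Then
\[
\nabla\log V=\frac{\nabla w}w-\iota_\circ(x-\xi),
\]
which is nonzero wherever $t=0$. Where $t>0$ we have $x-T(x)=\iota(\nabla w/w)$, and so
\[
\nabla\log V(x)=\iota_\circ(x-T(x))-\iota_\circ(x-\xi).
\]
Hence $x\in D$ is a critical point of $V$ if and only if $t(x)>0$ and $T(x)=\xi$. At such a point, \eqref{iota} gives $V(x)=t(x)$, and differentiating the last formula gives
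\[
D^2\log V(x)=-D\iota_\circ(x-\xi)\,DT(x).
\]
It follows that $1$ is a regular value of $V$, and that the critical points of $V$ in $\{V>1\}$ are exactly the points of $U\cap T^{-1}(\xi)$. They are nondegenerate. Since $\det D\iota_\circ<0$, the index of $\nabla\log V$ at each of them is $-\mathrm{sgn}\det DT(x)$.

\smallskip\noindent
\emph{Step 2: the superlevel set has no holes.} Let
\[
S=\{x\in D:w(x)>H_\circ(x-\xi)\}.
\]
Since $\xi\notin\partial D$, the closure of $S$ is a compact subset of $D$. By Step 1, $\partial S$ consists of finitely many disjoint $C^1$ Jordan curves, on which $\nabla\log V$ is a nonzero inner normal.

We claim that every component of $S$ is simply connected. Let $\Gamma\subseteq S$ be a Jordan curve and let $O$ be its interior. The set $S$, and hence $O$, lies in the disk with center $\xi$ and radius $\|w\|_{L^\infty}/c_H<\ell/2$. A component of $\R^2\setminus D$ meeting $O$ would be contained in $O$, which is impossible. Thus $\overline O\subseteq D$.

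For small $\varepsilon>0$, the cone $\phi(x)=H_\circ(x-\xi)+\varepsilon$ lies strictly below $w$ on $\Gamma$. It is a weak subsolution, because
\[
\dv\nabla G(\nabla\phi)=\dv\frac{x-\xi}{H_\circ(x-\xi)}=\frac1{H_\circ(x-\xi)}\ge0.
\]
By comparison $\phi\le w$ in $O$. Hence $O\subseteq S$, which proves the claim.

\smallskip\noindent
\emph{Step 3: the signed area inequality.} If $\xi\in D$, then $\xi\in S$ and $\langle\nabla\log V(x),x-\xi\rangle\to-1$ as $x\to\xi$. In this case $\xi$ is an isolated singularity of $\nabla\log V$, with index $1$. The zeros of this field in $S$ are isolated and stay away from $\xi$ and $\partial S$, so there are finitely many.

By Step 2 and the Poincar\'e--Hopf Theorem, the indices in each component of $S$ add up to $1$. Therefore
\[
\mathbf 1_D(\xi)-\sum_{x\in U\cap T^{-1}(\xi)}\mathrm{sgn}\det DT(x)=\#\{\text{components of }S\}\ge\mathbf 1_D(\xi).
\]
So the sum is nonpositive for almost every $\xi$. Integrating in $\xi$ and using the area formula, we get
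\begin{equation}\label{area}
\int_U\det DT\,dx\le0.
\end{equation}

\smallskip\noindent
\emph{Step 4: computation of the Jacobian.} We set
\[
A=\nabla G(\nabla w)=t^{p-1}n,\qquad Z=(\dv n)\,n-(Dn)\,n,
\]
where $(Dn)_{ij}=\partial_jn_i$. Euler's identity $\langle n,\nabla w\rangle=t$ and the equation $\dv A=-g$ give
\begin{equation}\label{id1}
\dv(wA)=t^p-w\,g,\qquad t\,\dv n+(p-1)\,\langle n,\nabla t\rangle=-g\,t^{2-p}.
\end{equation}
Since $D^2H(z)\,z=0$, we have $(Dn)^{\mathsf T}\nabla w=0$. Consequently
\begin{equation}\label{id2}
\det Dn=0,\qquad\dv Z=2\det Dn=0,\qquad\langle Z,\nabla w\rangle=t\,\dv n.
\end{equation}
Observe that $Z=\mathrm{adj}(Dn)\,n$. Thus, for every smooth function $\psi$,
\[
\det D(\psi\,n)=\det(\psi\,Dn+n\otimes\nabla\psi)=\psi\,\langle\nabla\psi,Z\rangle=\frac12\dv(\psi^2Z).
\]
We take $\psi=w/t$ and use $\det(I-B)=1-\mathrm{tr}\,B+\det B$. This yields
\[
\det DT=1-\dv(w\,t^{-p}A)+\frac12\dv(w^2\,t^{-2}Z).
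\]
On $\overline U$ we now consider the vector field
\[
Y=w\,(1-t^{-p})\,A+\frac{w^2}2\,(t^{-2}-1)\,Z-(p-1)\,w\,\rho(t)\,A.
\]
By \eqref{id1}, \eqref{id2} and \eqref{algebra}, in $U$ we have
\[
\begin{split}
\det DT-\dv Y&=1-\dv(wA)+\frac12\dv(w^2Z)+(p-1)\dv\big(\rho(t)\,wA\big)\\
&=1-\big(1-(p-1)\rho(t)\big)(t^p-w\,g)+w\,\big[t\,\dv n+(p-1)\langle n,\nabla t\rangle\big]\\
&=\Psi(t)+w\,g\,\big[1-(p-1)\rho(t)-t^{2-p}\big]\\
&=\Psi(t)-w\,g\,\rho(t).
\end{split}
\]
At each point of $\partial U$ either $w=0$ or $t=1$, so $Y=0$ on $\partial U$. The extension of $Y$ by zero is then Lipschitz with compact support, and hence $\int_U\dv Y\,dx=0$. Now \eqref{goal} follows from \eqref{area}.
\end{proof}

\begin{Remark}[An explicit inequality]
If $D$ is simply connected, we can take $\ell=+\infty$ and \eqref{mono} holds for all $\lambda>0$. Let $\max\{2,p\}<q<2p$. Multiply \eqref{mono} by $\lambda^{q-2p}$, integrate by parts, and use that $q\int_1^\infty\Theta(\tau)\,\tau^{-q-1}d\tau=\int_1^\infty\rho(\tau)\,\tau^{p-q-1}d\tau$. The result is
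\[
\int_DH(\nabla w)^q\,dx\le\frac q{2p-q}\int_Dw\,g\,H(\nabla w)^{q-p}\,dx,
\]
which displays the threshold $2p$.
\end{Remark}

\subsection{Construction of barriers}

\begin{Proposition}\label{prop:barrier}
Let $D\subseteq B_4$ be an open set such that every component of $\R^2\setminus D$ has diameter at least $1$. Let $g\in L^\gamma(D)$ be nonnegative, with $\gamma>2$. Then the solution of \eqref{aux} satisfies
\[
\|\nabla w\|_{L^{2p,\infty}(D)}\le C(p,G,\gamma)\,\|g\|_{L^\gamma(D)}^{\frac1{p-1}}.
\]
\end{Proposition}
\begin{proof}
We may assume that $\gamma<\infty$ and $\|g\|_{L^\gamma(D)}=1$. Suppose first that $D$ and $g$ are as in Proposition \ref{prop:mono}, so that $\mathcal N=\|t\|_{L^{2p,\infty}(D)}$ is finite. The standard $L^\infty$ estimate gives $\|w\|_{L^\infty}\le C$. Hence \eqref{mono} holds for $\lambda\ge\lambda_0$, with $\lambda_0=\lambda_0(p,G,\gamma)>0$. We have
\[
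\int_0^\infty\lambda^{p-1}\rho\Big(\frac t\lambda\Big)\,d\lambda=\frac{t^p}{2p\,(p-1)}.
\]
Integrating \eqref{mono} from $\lambda_0$ to $\lambda\ge\lambda_0$, we obtain
\[
\begin{split}
\Theta(2)\,\lambda^{2p}\,|\{t>2\lambda\}|\le M(\lambda)&\le M(\lambda_0)+C\int_Dw\,g\,t^p\,dx\\
&\le C\int_Dt^{p+1}\,dx+C\,\|t\|^p_{L^{p\gamma'}(D)}.
\end{split}
\]
For $\lambda<\lambda_0$ the left-hand side is bounded by a constant. Both $p+1$ and $p\gamma'$ are smaller than $2p$. Thus \eqref{kolmogorov} gives $\mathcal N^{2p}\le C\,(1+\mathcal N^{p+1}+\mathcal N^p)$, and so $\mathcal N\le C$.

In the general case, exhaust $D$ by smooth open sets $D_k'\Subset D$. Let $D_k$ be the union of $D_k'$ and of those components of $\R^2\setminus D_k'$ which are contained in $D$. Then $D_k\subseteq D$ is smooth. Each component of its complement contains a component of $\R^2\setminus D$, and so has diameter at least $1$. Take smooth positive functions $g_k\to g$ in $L^\gamma(D)$, and let $w_k$ minimize $\int(G(\nabla\varphi)-g_k\varphi)\,dx$ in $W^{1,p}_0(D_k)$. The sequence $w_k$ is bounded in $W^{1,p}_0(D)$. Every $\varphi\in C^\infty_0(D)$ is a competitor for $k$ large, so any weak limit point minimizes the limit functional and equals $w$. The estimate passes to the limit by lower semicontinuity.
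\end{proof}

\subsection{A local estimate up to the boundary}

\begin{Proposition}\label{prop:local}
Let Assumptions \ref{ass:2} hold, let $u\in\DD(\Omega)$, and let $B\subseteq\R^2$ be any disk, of radius $r$. Suppose that $-\dv\nabla G(\nabla u)=f$ in $\Omega\cap2B$, with $f\in L^\gamma(\Omega\cap2B)$ and $\gamma>2$. Then
\[
\|\nabla u\|_{L^{2p,\infty}(B)}\le C\,r^{\frac1p}\left[\Big(\fint_{2B}|\nabla u|^p\,dx\Big)^{\frac1p}+\Big(r^{1-\frac2\gamma}\|f\|_{L^\gamma(\Omega\cap2B)}\Big)^{\frac1{p-1}}\right],
\]
with $C=C(p,G,\gamma)$.
\end{Proposition}
\begin{proof}
\emph{Step 1: reduction.} Cover $B$ by a bounded number of disks $B_\varrho(x)$, with $x\in B$ and $\varrho=r/40$. If $B_{2\varrho}(x)\subseteq\Omega$, we use Lemma \ref{lm:interior}(2) and the Poincar\'e inequality. Otherwise there is $y\notin\Omega$ with $B_\varrho(x)\subseteq B_{3\varrho}(y)$ and $B_{30\varrho}(y)\subseteq2B$. By translation, scaling and homogeneity, it is therefore enough to prove that $\|\nabla u\|_{L^{2p,\infty}(B_{1/2})}\le C$ when $0\notin\Omega$, the equation holds in $\Omega\cap B_5$, and
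\[
\|\nabla u\|_{L^p(B_5)}\le1,\qquad\|f\|_{L^\gamma(\Omega\cap B_5)}\le1.
\]
In this situation $\|u\|_{L^p(B_5)}\le C$, by \eqref{circles}. The functions $\eta^p(\pm u-k)_+$ are admissible test functions for $k\ge0$ and $0\le\eta\in C^\infty_0(B_5)$. Thus De Giorgi's iteration gives $|u|\le C_1$ in $B_4$, with $C_1=C_1(p,G,\gamma)$.

\smallskip\noindent
\emph{Step 2: the barrier.} Let $K$ be the union of the components of $\overline{B_2}\setminus\Omega$ which meet $\overline{B_1}$. Each of them reaches $\partial B_2$, because the complement of $\Omega$ in the sphere is a continuum containing $\infty$. The set $K$ is compact, since Hausdorff limits of continua are continua. Hence $D=B_4\setminus K$ satisfies the hypothesis of Proposition \ref{prop:barrier}. It contains both $\Omega\cap B_4$ and $B_4\setminus\overline{B_2}$.

Let $w\ge0$ solve \eqref{aux} in $D$ with $g=L+|f|\,\mathbf 1_\Omega$, where $L>0$. If $|x|=3$, then $B_1(x)\subseteq D$. Comparing $w$ with the solution of \eqref{aux} in $B_1(x)$ with datum $L$, we find $w\ge c\,L^{1/(p-1)}$ on $B_{1/2}(x)$. We fix $L=L(p,G,\gamma)$ so that this bound exceeds $C_1$. Then $(\pm u-w)_+\in W^{1,p}_0(\Omega\cap B_3)$. By comparison and by Proposition \ref{prop:barrier},
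\[
|u|\le w\quad\text{in }\Omega\cap B_3,\qquad\|\nabla w\|_{L^{2p,\infty}}\le C.
\]

\smallskip\noindent
\emph{Step 3: conclusion.} Let $x\in\Omega\cap B_{1/2}$ and let $y\in\partial\Omega$ be a nearest point. Then $d=d(x)<1/2$ and $y\in K\cap B_1$. The component of $K$ through $y$ meets every circle $\partial B_\varrho(y)$ with $\varrho<1$. We apply Lemma \ref{lm:interior}(2) in $B_d(x)\subseteq B_{2d}(y)$, and then \eqref{circles} to $w$. This gives
\[
|\nabla u(x)|^p\le C\Big(1+d^{-p}\fint_{B_{2d}(y)}w^p\Big)\le C\Big(1+\mathcal M(|\nabla w|^p)(x)\Big).
\]
Since $\mathcal M$ is bounded on $L^{2,\infty}$, the proof is complete.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:4}

Once \eqref{CZ} is known, the last assertion of (a) follows from Lemma \ref{lm:density}, and (b) follows from Lemma \ref{lm:data} with $V=\mathcal A(x,\nabla u)$. So it suffices to prove \eqref{CZ} and (c). In Parts 1 and 2 we fix a representation $f=g-\dv F$ such that
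\[
k:=(|F|+d\,|g|)^{\frac1{p-1}}\in L^q(\Omega),
\]
and we bound the left-hand side of \eqref{CZ} by $C\,\|k\|_{L^q}$.

\subsection{Part 1: the general case}
Put $\hh=\hh_p(\Omega)$ and $L=8\,(N+1)$. Using a bump function in a Whitney ball as a competitor, we see that $\hh\le C(N,p)$. We can thus choose $\kappa=\kappa(N,p,\Lambda_1,\Lambda_2)$ so that (I) implies
\begin{equation}\label{choice}
\delta\le\delta_*\qquad\text{and}\qquad\delta\,L\le\frac{\Lambda_1}{4p\,\Lambda_2}\,\hh^{1/p}.
\end{equation}

\smallskip\noindent
\emph{Step 1: the weight.} Let $a_j=(\fint_{2\mathcal B_j}|u/d|^p\,dx)^{1/p}$. Take a finite non-empty set $J$ of indices with $a_j>0$, and define
\[
\Sigma_J=\sum_{j\in J}a_j^q\,|\mathcal B_j|,\qquad W(x)=\max_{j\in J}\,a_j\Big(\frac{r_j}{r_j+|x-x_j|}\Big)^{N+1}.
\]
The function $W$ is positive, bounded and Lipschitz. Since $d(x)\le8\,(r_j+|x-x_j|)$, it satisfies
\begin{equation}\label{weight}
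|\nabla W|\le\frac{L\,W}d,\qquad W\ge3^{-N-1}a_j\ \text{ on }2\mathcal B_j\ \ (j\in J),\qquad\int_\Omega W^q\,dx\le C\,\Sigma_J.
\end{equation}

\smallskip\noindent
\emph{Step 2: a weighted energy estimate.} The three quantities
\[
\mathsf X=\|W^\delta\,\nabla u\|_{L^p},\qquad\mathsf Y=\|W^\delta\,u/d\|_{L^p},\qquad\mathsf Z=\|W^\delta\,k\|_{L^p}\le\|W\|_{L^q}^\delta\,\|k\|_{L^q}
\]
are finite. Hardy's inequality for $u\,W^\delta\in X^p(\Omega)$ gives $\hh^{1/p}\,\mathsf Y\le\mathsf X+\delta L\,\mathsf Y$. By \eqref{choice}, it follows that $\mathsf Y\le2\,\hh^{-1/p}\,\mathsf X$.

We test the equation with $\zeta_n\,u\,W^{p\delta}$, where $\zeta_n$ is defined in \eqref{cutoff}. As $n\to\infty$, the terms containing $\nabla\zeta_n$ tend to $0$ by dominated convergence. By \eqref{weight} and H\"older's inequality we are left with
\[
\Lambda_1\,\mathsf X^p\le\Lambda_2\,p\,\delta L\,\mathsf X^{p-1}\,\mathsf Y+\mathsf Z^{p-1}\big(\mathsf X+(1+p\,\delta L)\,\mathsf Y\big).
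\]
The first term on the right is at most $\Lambda_1\mathsf X^p/2$, again by \eqref{choice}. Hence $\mathsf X+\mathsf Y\le C\,\mathsf Z$.

\smallskip\noindent
\emph{Step 3: conclusion.} By \eqref{weight}, the bounded overlap and Step 2,
\[
\Sigma_J\le C\,\mathsf Y^p\le C\,\mathsf Z^p\le C\,\Sigma_J^{\frac\delta{1+\delta}}\,\|k\|_{L^q}^p.
\]
Since $J$ is arbitrary, we get $\sum_ja_j^q\,|\mathcal B_j|\le C\,\|k\|_{L^q}^q$. Finally, Lemma \ref{lm:interior}(1) gives
\[
\int_{\mathcal B_j}\big(|\nabla u|^q+|u/d|^q\big)\,dx\le C\,a_j^q\,|\mathcal B_j|+C\int_{2\mathcal B_j}k^q\,dx.
\]
Summing over $j$ proves \eqref{CZ} in case (I).

\subsection{Part 2: the planar case}
By \eqref{pointwise}, we only have to estimate $\nabla u$.

\smallskip\noindent
\emph{Step 1: stopping disks.} Let $0<\varepsilon<1$, $\lambda>0$ and $\Phi=|\nabla u|^p+k^p/\varepsilon$. The averages of $\Phi$ on disks of radius $r$ tend to $0$ as $r\to\infty$, uniformly in the center. So for almost every $x$ with $\Phi(x)>\lambda$ there is a largest disk centered at $x$ on which the average equals $\lambda$, and these disks have bounded radii. Vitali's Lemma gives disjoint disks $\Delta_i$ such that
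\begin{equation}\label{stopping}
\fint_{\Delta_i}\Phi\,dx=\lambda,\qquad\fint_{10\Delta_i}\Phi\,dx\le\lambda,\qquad\Phi\le\lambda\ \text{ a.e. outside }\bigcup_i5\Delta_i.
\end{equation}

\smallskip\noindent
\emph{Step 2: comparison.} Let $v_i$ minimize $\int G(\nabla v)\,dx$ in $u+W^{1,p}_0(\Omega\cap10\Delta_i)$. By minimality, $\fint_{10\Delta_i}|\nabla v_i|^p\,dx\le C\lambda$. Proposition \ref{prop:local} with $f=0$ gives $\|\nabla v_i\|^{2p}_{L^{2p,\infty}(5\Delta_i)}\le C\lambda^2|\Delta_i|$. Therefore
\begin{equation}\label{tail}
\int_{5\Delta_i\cap\{|\nabla v_i|^p>\mu\}}|\nabla v_i|^p\,dx\le C\,\frac{\lambda^2}\mu\,|\Delta_i|,\qquad\text{for every }\mu>0.
\end{equation}
We test the equations of $u$ and $v_i$ with $u-v_i$ and use Hardy's inequality in $\Omega$. We get
\[
\int\langle\nabla G(\nabla u)-\nabla G(\nabla v_i),\nabla u-\nabla v_i\rangle\,dx\le C\,\|k\|_{L^p(10\Delta_i)}^{p-1}\,\|\nabla u-\nabla v_i\|_{L^p}\le C\,\varepsilon^{\frac1{p'}}\lambda\,|\Delta_i|.
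\]
By \eqref{monotone}, together with H\"older's inequality if $p<2$, this implies
\begin{equation}\label{close}
\int|\nabla u-\nabla v_i|^p\,dx\le C\,\varepsilon^b\,\lambda\,|\Delta_i|,\qquad\text{where }b=\frac{\min\{1,p/2\}}{p'}.
\end{equation}

\smallskip\noindent
\emph{Step 3: level sets.} Let $L>1$, choose $\varepsilon$ so that $\varepsilon^b=1/L$, and set
\[
e(\lambda)=\int_{\{|\nabla u|^p>\lambda\}}|\nabla u|^p\,dx.
\]
At each point we have either $|\nabla u|\le2\,|\nabla u-\nabla v_i|$ or $|\nabla u|\le2\,|\nabla v_i|$. Thus \eqref{close} and \eqref{tail} with $\mu=2^{-p}L\lambda$ give
\[
e(L\lambda)\le\frac CL\sum_i\lambda\,|\Delta_i|.
\]
By the first property in \eqref{stopping},
\[
\frac\lambda2\,|\Delta_i|\le\int_{\Delta_i\cap\{|\nabla u|^p>\lambda/4\}}|\nabla u|^p\,dx+\frac1\varepsilon\int_{\Delta_i\cap\{k^p>\varepsilon\lambda/4\}}k^p\,dx.
\]
The disks are disjoint, so for some $C_2=C_2(p,G)$
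\[
e(L\lambda)\le\frac{C_2}L\Big(e(\lambda/4)+\frac1\varepsilon\int_{\{k^p>\varepsilon\lambda/4\}}k^p\,dx\Big).
\]
Let $I(R)=\int_0^R\lambda^{\delta-1}e(\lambda)\,d\lambda$, which is finite because $e$ is bounded. We multiply the last inequality by $\lambda^{\delta-1}$ and integrate over $(0,R/L)$. This yields
\[
I(R)\le4\,C_2\,L^{\delta-1}\,I(R)+C(p,G,\delta,L)\int_\Omega k^q\,dx.
\]
Since $\delta<1$, we can fix $L$ such that $4\,C_2\,L^{\delta-1}\le1/2$ and absorb the first term. As $R\to\infty$ we have $\delta\,I(R)\to\int_\Omega|\nabla u|^q\,dx$. This proves \eqref{CZ} in case (II).

\subsection{Part 3: the endpoint}
If $f=0$ then $u=0$, so we suppose that $f\ne0$. Estimate \eqref{endpoint} is invariant under $u(x)\mapsto a\,u(b\,x)$, and we can choose $a,b>0$ so that
\[
\|\nabla u\|_{L^p(\Omega)}=\|f\|_{L^\gamma(\Omega)}=1.
\]
Construct the disks \eqref{stopping} for $\Phi=|\nabla u|^p$ and $\lambda=1$. Then $\sum_i|\Delta_i|\le1$, and in particular the radii are at most $1$. Since $\gamma>2$, Proposition \ref{prop:local} gives $\|\nabla u\|^{2p}_{L^{2p,\infty}(5\Delta_i)}\le C\,|\Delta_i|$. Hence for $\tau\ge1$
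\[
\tau^{2p}\,|\{|\nabla u|>\tau\}|\le C\sum_i|\Delta_i|\le C.
\]
For $\tau<1$ the same bound follows from Chebyshev's inequality. Thus $\|\nabla u\|_{L^{2p,\infty}}\le C$.

By \eqref{kolmogorov}, the extension of $u$ by zero satisfies $\int_{B_r}|\nabla u|\,dx\le C\,r^{2-1/p}$ on every disk of $\R^2$. Morrey's Lemma \cite[Theorem 7.19]{GT} then gives the H\"older estimate. If $y\in\partial\Omega$, then \eqref{circles} gives $\fint_{B_r(y)}|u|\,dx\le C\,r^{1-1/p}$ for all $r>0$, and so $u(y)=0$. \qed

\section{Examples: sharpness of the result}\label{sec:5}

\subsection{The slit disk}

\begin{Proposition}\label{prop:slit}
Let $\Omega=B_1\setminus([0,1)\times\{0\})$. Let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_pu=f$, where $f\ge0$ is bounded and not identically zero. Then $\nabla u\notin L^{2p}(\Omega)$, and $u\notin C^{0,\alpha}(\overline\Omega)$ for $\alpha>1-1/p$.
\end{Proposition}
\begin{proof}
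In the slit plane there is a positive $p$-harmonic function of the form $h=\varrho^{1-1/p}\phi(\vartheta)$, with $\phi\in C^1([0,2\pi])$ and $\phi(0)=\phi(2\pi)=0$, see \cite{Ar,LS}. We have $u>0$ in $\Omega$. Hopf's Lemma on the two sides of the slit gives $u\ge c\,h$ on $\partial B_{1/2}$, for some $c>0$. By comparison, the same holds in $B_{1/2}$. So $u(x)\ge c'\,|x|^{1-1/p}$ in the left half of $B_{1/2}$, where $d(x)=|x|$. This proves the second claim and shows that $u/d\notin L^{2p}$. The first claim follows from \eqref{pointwise}.
\end{proof}

\subsection{A non-homogeneous integrand}
We let the anisotropy of $G$ rotate with $\log|z|$ and we bend the slit into a spiral. The change in the singular exponent is computed by means of the $J$-integral of fracture mechanics \cite{Ri}.

\begin{Proposition}\label{prop:spiral}
There exist a uniformly convex $G\in C^{1,1}(\R^2)$ comparable to $|z|^2$, a bounded simply connected open set $\Omega\subseteq\R^2$ and $u\in W^{1,2}_0(\Omega)$, such that $\dv\nabla G(\nabla u)\in L^\infty(\Omega)$ and $\nabla u\notin L^q(\Omega)$ for some $q<4$.
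\end{Proposition}
\begin{proof}
We identify $\R^2$ with $\mathbb C$ and set
\[
P(x_1,x_2)=(x_1+x_2,x_2),\qquad G_0(z)=\tfrac12\,|P^{-\mathsf T}z|^2,\qquad G_\beta(z)=G_0(|z|^{-i\beta}z).
\]
Then $G_\beta(\tau^{1+i\beta}z)=\tau^2G_\beta(z)$ for $\tau>0$. Hence the eigenvalues of $D^2G_\beta$ are those taken on the unit circle. For small $\beta$, it follows that $G_\beta$ is uniformly convex and $C^{1,1}$.

For $(\alpha,\omega)$ close to $(1/2,0)$ we put $\beta=\omega/(\alpha-1)$. In the complement of the spiral $\Sigma=\{\tau^{1+i\omega}:\tau>0\}\cup\{0\}$, we look for a solution of $\dv\nabla G_\beta(\nabla h)=0$ of the form
\[
h(\varrho\,e^{i\vartheta})=\varrho^\alpha\,\phi(\vartheta-\omega\log\varrho),\qquad0<\vartheta-\omega\log\varrho<2\pi.
\]
Under $x\mapsto\tau^{1+i\omega}x$, both $\nabla h$ and $\nabla G_\beta(\nabla h)$ are multiplied by $\tau^{\alpha-1+i\omega}$. So it is enough to impose the equation on the unit circle. There it is a second order ODE for $\phi$, in which the coefficient of $\phi''$ is positive by ellipticity. This ODE is smooth in all variables and parameters as long as $(\phi,\phi')\ne(0,0)$.

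We prescribe $\phi(0)=0$ and $\phi'(0)=1$. For $\omega=0$ the solution is $h(x)=\alpha^{-1}\,\mathrm{Im}\,(Px)^\alpha$, and $\phi(2\pi)=\alpha^{-1}\sin(2\pi\alpha)$ has a simple zero at $\alpha=1/2$. By the Implicit Function Theorem there is a smooth function $\alpha(\omega)$, with $\alpha(0)=1/2$, for which $\phi(2\pi)=0$.

We claim that $\alpha'(0)=1/2$. The tensor defined by
\[
\mathbb T\,\nu=G_\beta(\nabla h)\,\nu-\langle\nabla G_\beta(\nabla h),\nu\rangle\,\nabla h
\]
is divergence free. Its outward flux through $\partial B_\varrho\setminus\Sigma$ equals $\varrho^{2\alpha-1+i\omega}\,\mathbf J(\omega)$, where $\mathbf J(\omega)\in\mathbb C$ is the flux for $\varrho=1$. Since $h=0$ on both sides of $\Sigma$, the vector $\mathbb T\nu$ is normal to $\Sigma$ when $\nu$ is. By the Divergence Theorem in a slit annulus, the derivative of the flux at $\varrho=1$ is therefore orthogonal to the tangent vector $1+i\omega$. In other words,
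\begin{equation}\label{Jint}
\mathrm{Re}\big[(2\,\alpha(\omega)-1+i\omega)\,(1-i\omega)\,\mathbf J(\omega)\big]=0.
\end{equation}
For $\omega=0$ we have $h=h_0\circ P$, with $h_0(y)=2\,\mathrm{Im}\sqrt y$. Then $\mathbb T=P^{\mathsf T}\,\mathbb T_0\,P^{-\mathsf T}$, where $\mathbb T_0$ is the tensor associated with $h_0$ and $|z|^2/2$. A direct computation shows that the flux of $\mathbb T_0$ through the unit circle is $(\pi,0)$. The flux through $P(\partial B_1)$ is the same, since both curves meet the slit at the point $1$. As $\det P=1$, we find $\mathbf J(0)=P^{\mathsf T}(\pi,0)=\pi\,(1+i)$. Differentiating \eqref{Jint} at $\omega=0$ gives $2\,\alpha'(0)-1=0$, as claimed.

Now fix a small $\omega<0$, so that $\alpha<1/2$. Take $G=G_\beta$, $\Omega=B_1\setminus\Sigma$ and $u=\zeta\,h$, where $\zeta\in C^\infty_0(B_1)$ equals $1$ near the origin. Then $u\in W^{1,2}_0(\Omega)$. The function $\dv\nabla G(\nabla u)$ vanishes near the origin and is bounded elsewhere in $\Omega$. Since $|\nabla h|$ is comparable to $|x|^{\alpha-1}$, we have $\nabla u\notin L^q(\Omega)$ for $q=2/(1-\alpha)<4$.
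\end{proof}

\subsection{Dependence on the thickness constant}

\begin{Proposition}\label{prop:cantor}
Let $1<p\le N$. There is $c=c(N,p)>0$ with the following property. For every $0<\delta<1/p'$ there is a bounded set $\Omega\in\mathrm{UT}_p(c\,\delta^{p-1})$ for which the solution $u\in W^{1,p}_0(\Omega)$ of $-\Delta_pu=1$ satisfies $\nabla u\notin L^{p(1+\delta)}(\Omega)$.
\end{Proposition}
\begin{proof}
Set $\varepsilon=(p-1)\,\delta$ and $\sigma=N-p+\varepsilon\in(0,N)$. Let $E\subseteq[0,1]^N$ be the Cantor set obtained by keeping, at each stage, the $2^N$ corner cubes with ratio $2^{-N/\sigma}$. Let $\mu$ be its natural probability measure. For $x\in E$ and $0<r\le4$ we have
\begin{equation}\label{regular}
\mu\big(\overline{Q_r(x)}\big)\simeq r^\sigma,\qquad|\{\mathrm{dist}(\cdot,E)<r\}|\simeq r^{p-\varepsilon},
\end{equation}
with constants depending only on $N$. We take $\Omega=Q_2(0)\setminus E$.

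For such $x$ and $r$, let $\nu$ be the restriction of $\mu$ to $\overline{Q_r(x)}$. Let $\varphi\in C^\infty_0(Q_{2r}(x))$ satisfy $\varphi\ge1$ on $\overline{Q_r(x)}\setminus\Omega$. Wolff's inequality \cite[Theorem 4.5.2]{AH}, in dual and rescaled form, gives
\[
\begin{split}
\nu(E)\le\int\varphi\,d\nu&\le C\,\|\nabla\varphi\|_{L^p}\left(\int\!\!\int_0^r\Big(\frac{\nu(B_\varrho(y))}{\varrho^{N-p}}\Big)^{\frac1{p-1}}\frac{d\varrho}\varrho\,d\nu(y)\right)^{\frac1{p'}}\\
&\le C\,\|\nabla\varphi\|_{L^p}\Big(\frac{r^\delta}\delta\,\nu(E)\Big)^{\frac1{p'}}.
\end{split}
\]
Hence $\|\nabla\varphi\|_{L^p}^p\ge c\,\delta^{p-1}r^{N-p}$. If instead $r>4$ or $x\notin Q_2(0)$, at least half of the volume of $Q_r(x)$ lies outside $\Omega$. In that case the capacity is at least $c\,r^{N-p}$, by the Poincar\'e inequality. Thus $\Omega\in\mathrm{UT}_p(c\,\delta^{p-1})$.

Suppose that $\nabla u\in L^{p(1+\delta)}$. Then $|\nabla u|^{p-1}\in L^s$ with $s=p'\,(1+\delta)$, and
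\[
s'=p-\frac{p\,\varepsilon}{1+p\,\delta}<p-\varepsilon.
\]
Let $\psi_r=\chi(\mathrm{dist}(\cdot,E)/r)$, with $\chi$ as in \eqref{cutoff}. By \eqref{regular}, $\|\nabla\psi_r\|_{L^{s'}}\to0$ as $r\to0$. Testing with $\psi_r\,\varphi$, where $\varphi\in C^\infty_0(Q_2(0))$, we find that $-\Delta_pu=1$ in the whole cube $Q_2(0)$. So $u$ is bounded below by a positive constant near $E$. By \eqref{regular} this implies $u/d\notin L^p(\Omega)$, which contradicts \eqref{hardythick}.
\end{proof}

\subsection{Necessity of Hardy's inequality}

\begin{Proposition}\label{prop:necessary}
Let $\Omega\subsetneq\R^N$ support the $L^p$ Poincar\'e inequality. Suppose that, for some $\delta>0$ and $C>0$, estimate \eqref{CZ} holds for every $u\in W^{1,p}_0(\Omega)$ with $f=-\Delta_pu$. Then $\hh_p(\Omega)\ge C^{1-p}$.
\end{Proposition}
\begin{proof}
Let $K\subseteq\Omega$ be compact with $|K|>0$. The quotient $\int_\Omega|\nabla u|^p\,dx/\int_K|u/d|^p\,dx$ attains its infimum $\mu_K$ in $W^{1,p}_0(\Omega)$. A minimizer solves $-\Delta_pu=\mu_K\,\mathbf 1_K\,d^{-p}\,|u|^{p-2}u$ and is locally bounded, so $0<\|u/d\|_{L^q(K)}<+\infty$. From \eqref{CZ} we get
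\[
\|u/d\|_{L^q(K)}\le C\,\mu_K^{\frac1{p-1}}\,\|u/d\|_{L^q(K)}.
\]
Thus $\mu_K\ge C^{1-p}$ for every $K$, which is the claim.
\end{proof}

\section{Application to the Lane--Emden equation}\label{sec:6}

\begin{Corollary}
Let $\Omega\subsetneq\R^2$ be a simply connected open set. Let $1<p\le m<\infty$ be such that $\sigma:=p-2+2p/m>0$. Let $u\in W^{1,p}_0(\Omega)$ solve $-\Delta_pu=\lambda\,|u|^{m-2}u$ with $\lambda>0$, and set
\[
R=\Big(\lambda\,\|u\|_{L^m(\Omega)}^{m-p}\Big)^{\frac1\sigma}.
\]
Then for every $p<q<2p$ we have $u\in W^{1,q}_0(\Omega)$ and
\[
\|\nabla u\|_{L^q(\Omega)}\le C_{p,m,q}\,R^{1+\frac2m-\frac2q}\,\|u\|_{L^m(\Omega)}.
\]
Moreover,
\[
\|\nabla u\|_{L^{2p,\infty}(\Omega)}+[u]_{C^{0,1-\frac1p}(\overline\Omega)}\le C_{p,m}\,R^{1+\frac2m-\frac1p}\,\|u\|_{L^m(\Omega)}.
\]
\end{Corollary}
\begin{proof}
We may suppose that $u\ne0$, and we rescale as in \cite[Section 6]{BB}. The function $v(x)=R^{-2/m}\,u(x/R)/\|u\|_{L^m}$ solves $-\Delta_pv=|v|^{m-2}v$ in $R\,\Omega$, with $\|v\|_{L^m}=\|\nabla v\|_{L^p}=1$. The condition $\sigma>0$ means that $m$ is subcritical. Thus $\|v\|_{L^\infty}\le C_{p,m}$, by the standard estimate recalled in \cite[Section 6]{BB}. We apply case (II) and part (c) of the Main Theorem to $v$ with $\gamma=\infty$, and then scale back.
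\end{proof}

For $m=p$ we have $R=\lambda^{1/p}$, and we obtain the estimates of the Theorem in the Introduction. Their optimality follows from Proposition \ref{prop:slit}, applied to the first eigenfunction of the slit disk.

\appendix

\section{Thick complement and the Hardy constant}\label{app:A}

The following proof is Wannebo's argument \cite{Wa}, in which we keep track of $c_0$.

\begin{Proposition}\label{prop:hardy}
If $\Omega\in\mathrm{UT}_p(c_0)$, then $\hh_p(\Omega)\ge c(N,p)\,c_0^{p'}$.
\end{Proposition}
\begin{proof}
Let $\varphi$ be Lipschitz with compact support in $\Omega$. Maz'ya's inequality \cite[Theorem 14.1.2]{Maz} and the thickness condition give
\[
\int_{Q_{2r}(y)}|\varphi|^p\,dx\le\frac{C\,r^p}{c_0}\int_{Q_{2r}(y)}|\nabla\varphi|^p\,dx,\qquad\text{for }y\notin\Omega,\ r>0.
\]
Let $y$ run through a maximal $r$-separated subset of $\R^N\setminus\Omega$. The cubes $Q_{2r}(y)$ cover $\{d<r\}$ with bounded overlap, so
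\[
\int_{\{d<r\}}|\varphi|^p\,dx\le\frac{C\,r^p}{c_0}\int_{\{d<2\sqrt N\,r\}}|\nabla\varphi|^p\,dx.
\]
For $0<\beta\le1$, we multiply by $r^{-p-\beta-1}$ and integrate over $r>0$. We get
\[
\int_\Omega\frac{|\varphi|^p}{d^{p+\beta}}\,dx\le\frac C{c_0\,\beta}\int_\Omega\frac{|\nabla\varphi|^p}{d^\beta}\,dx.
\]
Replacing $\varphi$ by $\varphi\,d^{\beta/p}$, we obtain for some $C_3=C_3(N,p)\ge1$
\[
\int_\Omega\frac{|\varphi|^p}{d^p}\,dx\le\frac{C_3}{c_0\,\beta}\left(\int_\Omega|\nabla\varphi|^p\,dx+\beta^p\int_\Omega\frac{|\varphi|^p}{d^p}\,dx\right).
\]
Since $c_0\le1$, we can choose $\beta^{p-1}=c_0/(2\,C_3)$. Absorbing the last term gives $\hh_p(\Omega)\ge\beta^p$.
\end{proof}

\section{An interpolation inequality for the right-hand side}\label{app:B}

\begin{Lemma}\label{lm:data}
Let $\Omega\subsetneq\R^N$ be open, $\delta>0$ and $s=p'\,(1+\delta)$. Let $1<\gamma\le\infty$ satisfy $1/\gamma\le1/s+1/N$, and let $\theta$ be as in \eqref{mult}. If $V\in L^{p'}(\Omega;\R^N)$ and $f=-\dv V\in L^\gamma(\Omega)$, then
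\[
[f]_s\le C(N,p,\delta,\gamma)\,\|V\|_{L^{p'}(\Omega)}^{1-\theta}\,\|f\|_{L^\gamma(\Omega)}^\theta.
\]
\end{Lemma}
\begin{proof}
We have $0<\theta\le1$ and
\begin{equation}\label{theta}
\frac1s=\frac{1-\theta}{p'}+\theta\,\Big(\frac1\gamma-\frac1N\Big).
\end{equation}

\smallskip\noindent
\emph{Step 1: one ball.} Let $2B\subseteq\Omega$, and set $\mathsf v=\|V\|_{L^{p'}(2B)}$ and $\mathsf f=\|f\|_{L^\gamma(2B)}$. We construct a vector field $E$ such that
\begin{equation}\label{localE}
-\dv E=f\ \text{ in }B,\qquad\|E\|_{L^s(B)}\le C\,\mathsf v^{1-\theta}\,\mathsf f^{\,\theta}.
\end{equation}
By \eqref{theta} the estimate is scale invariant, so we take $B=B_1$. Let $\Gamma$ be the fundamental solution of $-\Delta$, let $\zeta\in C^\infty_0(B_2)$ equal $1$ on $B_1$, and put $E=\nabla\Gamma*(\zeta f)$. The Riesz potential estimates give $\|E\|_{L^s(B_1)}\le C\,\mathsf f$. This proves \eqref{localE} if $\mathsf f\le\mathsf v$.

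Otherwise $\mathsf f>\mathsf v>0$, and we define $\varrho\in(0,1)$ and $b$ by
\[
b=\varrho^{-\frac N{p'}}\,\mathsf v=\varrho^{1-\frac N\gamma}\,\mathsf f.
\]
Since $\zeta f=-\dv(\zeta V)+\langle\nabla\zeta,V\rangle$, the Calder\'on--Zygmund inequality gives $\|E\|_{L^{p'}(B_2)}\le C\,\mathsf v=C\,\varrho^{N/p'}\,b$.

Let $E_\varrho(x)=\fint_{B_\varrho(x)}E$ and $m=\max\{s,\gamma\}$. Young's inequality gives $\|E_\varrho\|_{L^m(B_1)}\le C\,\varrho^{N/m}\,b$. By the mean value property of $\nabla\Gamma$,
\[
|E(x)-E_\varrho(x)|\le C\int_{B_\varrho(x)}\frac{|\zeta f|(y)}{|x-y|^{N-1}}\,dy.
\]
Hence $\|E-E_\varrho\|_{L^m(B_1)}\le C\,\varrho^{1+N/m-N/\gamma}\,\mathsf f=C\,\varrho^{N/m}\,b$, and so $\|E\|_{L^m(B_1)}\le C\,\varrho^{N/m}\,b$. Interpolating between $L^{p'}$ and $L^m$, we get $\|E\|_{L^s(B_1)}\le C\,\varrho^{N/s}\,b$. By \eqref{theta}, this is \eqref{localE}.

\smallskip\noindent
\emph{Step 2: gluing.} Let $E_j$ be the field given by Step 1 on $\mathcal B_j$. Set $F=\sum_j\eta_jE_j$ and $g=\sum_j\langle\nabla\eta_j,E_j\rangle$. Then $f=g-\dv F$ and
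\[
\int_\Omega(|F|+d\,|g|)^s\,dx\le C\sum_j\|V\|_{L^{p'}(2\mathcal B_j)}^{s(1-\theta)}\,\|f\|_{L^\gamma(2\mathcal B_j)}^{s\theta}.
\]
By \eqref{theta} we have $s\,(1-\theta)/p'+s\,\theta/\gamma\ge1$. The conclusion follows from H\"older's inequality for sums and the bounded overlap.
\end{proof}

\end{document}
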